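\documentclass{amsart}

\usepackage{amssymb,hyperref,enumitem,mathtools}
\usepackage[alphabetic,initials,nobysame]{amsrefs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}

\title{A characterization of conformal weldings of the unit circle}
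\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the circle homeomorphisms that are conformal weldings of Jordan curves. An orientation-preserving homeomorphism $h$ is a conformal welding if and only if every point has zero capacity with respect to the continuous functions $u$ for which both $u$ and $u\circ h^{-1}$ lie in $H^{1/2}$. No regularity of $h$ is assumed. We deduce that being a welding is a local property, that a conjugacy between expansive and locally quasisymmetric circle maps is a welding as soon as it agrees with one on a single arc, and that every welding is realized by a curve of area zero.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine which homeomorphisms of the unit circle can be used to glue two disks conformally. The main theorem gives a necessary and sufficient condition that involves only the homeomorphism and is checked one point at a time.

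\subsection{Main welding theorem}
Let $\D^*=\widehat\C\setminus\overline\D$. An orientation-preserving homeomorphism $h\colon\mathbb S^1\to\mathbb S^1$ is a \textit{conformal welding} if there exist a Jordan curve $J$ with complementary regions $A,B$ and conformal maps $\phi\colon\D\to A$, $\psi\colon\D^*\to B$ whose boundary values satisfy $\phi=\psi\circ h$. In that case we say that $J$ \textit{realizes} $h$.

Welding is a basic step in the mating of dynamical systems of the circle. Luo and Ntalampekos \cite{LN24}, building on \cite{LMMN25}, showed that many conjugacies between piecewise quasiconformal circle maps extend to quasiconformal or David maps of the disk. They used the resulting weldings to mate Blaschke products and to uniformize parabolic basins. Extending $h$ and solving a Beltrami equation also gives the classical sufficient conditions, namely quasisymmetry \cites{Pfl60,LV73} and the conditions of Lehto \cite{Leh70} and David \cite{Dav88}. The random weldings of \cite{AJKS11} are obtained in the same way.

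At the opposite extreme, Bishop \cite{Bis07} proved that $h$ is a welding if it maps a set of zero logarithmic capacity onto the complement of such a set. The curve is then very far from unique. On the other hand, Oikawa \cite{Oik61} showed that the behavior of $h$ at a single point can prevent it from being a welding; see also \cite{Vai85}. For arbitrary $h$ there are results with weaker conclusions: $h$ agrees with a welding outside a set of small measure \cite{Bis07}, and it is a composition of two weldings \cite{Rod25}. See \cites{Ham02,Bis07} for the history of the problem of characterizing weldings. To our knowledge, no necessary and sufficient condition has been available.

For a function $u\colon\mathbb S^1\to\R$ we set
$$\|u\|_{1/2}^2=\int_{\mathbb S^1}|u(z)|^2\,|dz|+\int_{\mathbb S^1}\int_{\mathbb S^1}\frac{|u(z)-u(w)|^2}{|z-w|^2}\,|dz|\,|dw|.$$
We define the \textit{$h$-capacity} of a point $p\in\mathbb S^1$ by
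$$\capa_h(p)=\inf\bigl\{\|u\|_{1/2}^2+\|u\circ h^{-1}\|_{1/2}^2:\ u\in C(\mathbb S^1),\ u(p)=1\bigr\}.$$

\begin{theorem}[Welding criterion]\label{theorem:main}
An orientation-preserving homeomorphism $h\colon\mathbb S^1\to\mathbb S^1$ is a conformal welding if and only if
\begin{equation}\label{condition:W}
\capa_h(p)=0\quad\text{for every } p\in\mathbb S^1.\tag{W}
\end{equation}
\end{theorem}

The necessity of \eqref{condition:W} is elementary, and the content of the theorem is its sufficiency. If $h$ is quasisymmetric, then $\|u\circ h^{-1}\|_{1/2}$ is comparable to $\|u\|_{1/2}$, so the classical welding theorem is a special case. We make no assertion about the uniqueness of the curve.

\subsection{Local weldings and conjugacies of circle maps}
Suppose that $h$ agrees with a welding near each point. The local solutions need not be conformally compatible on overlaps, because weldings are not unique, so they cannot simply be patched. The criterion avoids this difficulty.

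\begin{corollary}[Locality]\label{corollary:local}
Let $h\colon\mathbb S^1\to\mathbb S^1$ be a homeomorphism. If each point has a neighborhood in which $h$ agrees with some conformal welding, then $h$ is a conformal welding.
\end{corollary}

For conjugacies of expansive maps, as studied in \cites{LMMN25,LN24}, one arc is enough.

\begin{corollary}[Conjugacies]\label{corollary:conjugacy}
Let $f,g\colon\mathbb S^1\to\mathbb S^1$ be expansive covering maps that are locally quasisymmetric, and let $h$ be an orientation-preserving homeomorphism with $h\circ f=g\circ h$. If $h$ agrees with a conformal welding on some arc, then $h$ is a conformal welding.
\end{corollary}

\subsection{Area of welding curves}
The proof of Theorem \ref{theorem:main} gives additional information about the curve.

\begin{theorem}[Area zero]\label{theorem:area}
Every conformal welding is realized by a Jordan curve of area zero.
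\end{theorem}

In particular, a Jordan curve of positive area is never determined by its welding up to M\"obius transformations. This is not a formal consequence of the non-removability of such a curve; see \cite{You18}.

\subsection{Outline of the proof}
We glue the two disks along $h$ and study continuous functions that have finite energy off the seam. For two such functions, Stokes' formula may fail across the seam. The defect is a pairing $\omega$, which can be thought of as area hidden in the seam. We work with algebras of functions that separate points and on which $\omega$ vanishes.

A planarity argument shows that the annihilator of an algebra satisfies a chain rule (Section \ref{section:algebras}). As a result, Dirichlet's principle within the algebra produces a conformal embedding of the two disks, in which each point of the seam becomes a vertical segment (Section \ref{section:slit}). Condition \eqref{condition:W} allows us to approximate this embedding in energy by continuous maps (Section \ref{section:capacity}). The segments lie on a null set of vertical lines, and we use this to fit the approximation into a new algebra, whose segments are much shorter (Section \ref{section:shrinking}). Iterating, we obtain a Jordan curve.

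Several ingredients are classical. The use of Dirichlet's principle to construct slit maps goes back to Hilbert and Courant \cite{Cou50}. The pairing $\omega$ is the difference of the symplectic forms of the two copies of $H^{1/2}$; see \cite{NS95}. The planarity argument is a form of Moore's triod theorem \cite{Moo29}, and the final iteration is in the spirit of Bing's shrinking criterion \cite{Dav86}. Condition \eqref{condition:W} resembles the requirement that points have zero modulus in Rajala's uniformization theorem \cite{Raj17}. Continuous functions with finite energy off a closed set are also the subject of Sobolev removability \cite{JS00}. See \cites{Nta26,OAI26} for recent results on removability, which we do not use.

\section{Preliminaries}

\subsection{Sobolev functions and univalent maps}
We use the following standard facts about the real space $W^{1,2}$ of a disk. Truncation, and composition with a smooth function of bounded gradient, are continuous operations that commute with the boundary trace. Two Sobolev functions have the same gradient a.e.\ on the set where they agree. The trace is a bounded operator onto $H^{1/2}$ with kernel $W^{1,2}_0$, and harmonic extension is a bounded right inverse.

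The next statement is the Loewner property of the plane \cite{Hei01}*{Chapter 8}.

\begin{lemma}\label{lemma:loewner}
For $\eta,R>0$ there exists $c(\eta,R)>0$ with the following property. Let $g\in W^{1,2}_{\loc}(\C)$ be continuous and let $E_1,E_2\subset\overline B(0,R)$ be continua of diameter at least $\eta$. If $\min_{E_1}g-\max_{E_2}g\geq\eta$, then $\int|\nabla g|^2\geq c(\eta,R)$.
\end{lemma}

Recall that if a continuum $K$ contains $w$ and is not contained in $B(w,\eta)$, then $K\cap\overline B(w,\eta)$ contains a continuum of diameter at least $\eta$.

\begin{lemma}\label{lemma:constant}
Let $K\subset\overline B(0,2)$ be a continuum and let $l$ be one of the functions $\Re,\Im$. Suppose that $g\in W^{1,2}_{\loc}(\C)$ is continuous, $\int|\nabla g|^2<c(\eta,2)$, and $g+l$ is constant on $K$. Then $\diam l(K)\leq3\eta$.
\end{lemma}
\begin{proof}
Otherwise, Lemma \ref{lemma:loewner} applies to subcontinua of $K$ within distance $\eta$ of points where $l|_K$ attains its minimum and its maximum.
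\end{proof}

A conformal map $F$ of $\D^*$ is \textit{normalized} if $F(z)=z+O(1/z)$ at $\infty$. By the area theorem and its consequences \cite{Pom75}*{Chapter 1}, there is a universal constant $C$ such that
\begin{equation}\label{eq:normalized}
\widehat\C\setminus F(\{|z|>\rho\})\subset\overline B(0,2\rho)\ \text{ for }\rho\geq1,\qquad |F(z)-z|\leq C/|z|\ \text{ for }|z|\geq2.
\end{equation}

\subsection{The glued sphere}
We fix $h$. Let $S$ be the oriented topological sphere obtained from the disjoint union of $\overline\D$ and $\overline{\D^*}$ by identifying $z\in\partial\D$ with $h(z)\in\partial\D^*$. We set $G=\D\cup\D^*\subset S$ and call $\Sigma=S\setminus G$ the \textit{seam}, which we identify with $\partial\D$. Thus $h$ is a welding if and only if there exists a homeomorphism $S\to\widehat\C$ that is conformal on $G$. All arcs are non-degenerate. Each $p\in\Sigma$ has arbitrarily small open disk neighborhoods $V$ such that $V\cap\D$ and $V\cap\D^*$ are connected. We call them \textit{standard}.

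A \textit{collar} is a closed annulus $N_r=\Sigma\cup\{z\in G: r\leq|z|\leq1/r\}$, where $0<r<1$. A \textit{cutoff} is a function $\zeta\colon S\to[0,1]$ that is smooth on $G$, equals $1$ near $\Sigma$, and is supported in a collar.

Let $W=W^{1,2}(G)$ and $W_0=W^{1,2}_0(G)$, taken with respect to the spherical metric, and let $\cE(u)=\int_G|\nabla u|^2$. We denote by $\cA$ the algebra of functions in $W$ that extend continuously to $S$. The restrictions of these functions to $\Sigma$ are precisely the continuous functions $u$ with $u,u\circ h^{-1}\in H^{1/2}$. Closures of subspaces are taken in $W$. If $X\subset W$ is closed, then $dX$ is closed in $L^2$, because $d$ has closed range and finite-dimensional kernel.

If $u$ is defined only near $\Sigma$, or has a pole in $G$, then we say that $u$ lies in a given space when $\zeta u$ does for a cutoff $\zeta$ with small support.

\subsection{The Stokes pairing}
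For $b,y\in W$ we define
$$\omega(b,y)=\int_G db\wedge dy.$$
This pairing is continuous and antisymmetric, and it vanishes if one argument lies in $W_0$. Hence it depends only on the traces, and it is defined for functions given near $\Sigma$. If $b,y$ have finite energy on $G_\rho=G\setminus\{|z|>\rho\}$ and are smooth near $|z|=\rho>1$, then
\begin{equation}\label{eq:stokes}
\int_{G_\rho}db\wedge dy=\omega(b,y)+\int_{|z|=\rho}b\,dy.
\end{equation}
If $y$ is smooth near the circle, then \eqref{eq:stokes} also holds for continuous $b$ of finite energy.

Let $\cB\subset\cA$. A \textit{$\cB$-form} is a $1$-form $\theta$, defined on $G$ near $\Sigma$, that near each point of $\Sigma$ equals $db$ for some $b\in\cB$. It has a continuous multivalued primitive on a collar. The increments of the primitive along the two boundary circles of the collar coincide, and we denote this \textit{period} by $\per\theta$. We set
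$$\omega(\theta,y)=\int_G\theta\wedge d(\zeta y),$$
where $\zeta$ is any cutoff with small support. Then $\omega(db,y)=\omega(b,y)$, and
\begin{equation}\label{eq:period}
\omega(\theta,1)=0,\qquad\omega(\theta,1_\D)=-\per\theta.
\end{equation}
If $N$ is a collar and $\theta,y$ are smooth on $N\cap G$, then Stokes' formula gives
\begin{equation}\label{eq:collar}
\omega(\theta,y)=\int_{N\cap G}\theta\wedge dy+\int_{\partial N}y\,\theta.
\end{equation}

\section{Algebras on the seam}\label{section:algebras}

\subsection{Admissible algebras}
\begin{definition}
A set $\cB\subset\cA$ is an \textit{admissible algebra} if it has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $b_1,\dots,b_n\in\cB$ and $\psi\in C^\infty(\R^n)$, then $\psi(b_1,\dots,b_n)\in\cB$.
\item If $a\in\cA$ agrees on $\Sigma$ with an element of $\cB$, then $a\in\cB$.
\item $\cB$ separates the points of $\Sigma$.
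\end{enumerate}
Its \textit{annihilator} is
$$\cB^\circ=\{y\in W:\omega(\theta,y)=0\text{ for every $\cB$-form }\theta\}.$$
We say that $\cB$ is \textit{isotropic} if $\cB\subset\cB^\circ$.
\end{definition}

An admissible algebra contains the constants and $C_c^\infty(G)$, so it separates the points of $S$. By compactness and (i), it contains partitions of unity subordinate to any open cover of $S$. Consequently, a $\cB$-form of period zero equals $db$ near $\Sigma$ for some $b\in\cB$.

The closure $\overline\cB$ contains $W_0$ and is stable under composition with smooth functions of bounded gradient. In particular, it is stable under products of bounded elements. The space $\cB^\circ$ is closed, contains $W_0$ and the constants, and satisfies $\omega(\overline\cB,\cB^\circ)=0$.

\begin{lemma}\label{lemma:step}
Suppose that $b\in\cA$ is non-constant on an open arc $I\subset\Sigma$. Then there exists an $\cA$-form of period $1$ that vanishes near $\Sigma\setminus I$ and near each point of $\Sigma$ equals $d(\phi\circ b)$ for some smooth $\phi$.
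\end{lemma}
\begin{proof}
Choose a positively oriented arc $[p,q]\subset I$ with $b(p)\neq b(q)$. Let $\phi$ be a smooth function that equals $0$ near $b(p)$ and $1$ near $b(q)$. The required form is $d(\phi\circ b)$ near $[p,q]$ and $0$ near the complementary arc.
\end{proof}

Thus, for admissible $\cB$ there exist $\cB$-forms of period $1$ supported near any given arc. By \eqref{eq:period}, we have $1_\D\notin\cB^\circ$, and
\begin{equation}\label{eq:normalize}
\text{if $\omega(b,y)=0$ for all $b\in\cB$, then $y+c1_\D\in\cB^\circ$ for some $c\in\R$.}
\end{equation}

We say that $b\in\cA$ is \textit{nowhere constant} if it is non-constant on every arc of $\Sigma$. A \textit{local function of $b$} is an element of $\cA$ that near each point of $\Sigma$ equals $\phi\circ b$ for some smooth $\phi$, which may depend on the point. Let $\cL(b)$ be the set of elements of $\cA$ that agree on $\Sigma$ with a local function of $b$.

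If $b$ is nowhere constant, then $\cL(b)$ is admissible. Indeed, let $p,q\in\Sigma$ be distinct. Apply Lemma \ref{lemma:step} to the two arcs of $\Sigma\setminus\{p,q\}$ and subtract the resulting forms. The difference has period zero, and its primitive is a local function of $b$ that separates $p$ from $q$.

\subsection{The chain rule}
The following proposition is the key property of annihilators.

\begin{proposition}[Chain rule]\label{prop:chain}
Let $\cB$ be admissible, $y_1,\dots,y_n\in\cB^\circ$, and let $\chi\in C^\infty(\R^n)$ have bounded gradient. Then $\chi(y_1,\dots,y_n)\in\cB^\circ$.
\end{proposition}

\begin{proof}
Set $y=\chi(y_1,\dots,y_n)$ and $L=\sup|\nabla\chi|$, and let $\theta$ be a $\cB$-form with period $\tau$. Since only traces matter, we may assume that each $y_k$ is harmonic on $G$.

The form $\theta$ has a continuous primitive $b$ on a collar, with values in $\R/\tau\mathbb Z$. On each half of the collar we replace $b$ by the multivalued harmonic function with the same period and boundary values. This changes $\theta$ by the differential of a function vanishing on $\Sigma$. Hence $\theta=db$ remains a $\cB$-form and $\omega(\theta,y)$ is unchanged.

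Let $N$ be a smaller collar. We will show that
\begin{equation}\label{eq:chain_claim}
\left|\int_{\partial N}y\,db\right|\leq L\sum_{k=1}^n\int_{N\cap G}|\nabla b||\nabla y_k|.
\end{equation}
By \eqref{eq:collar}, this bounds $|\omega(\theta,y)|$ by twice the right-hand side of \eqref{eq:chain_claim}. That quantity tends to zero as $N$ shrinks to $\Sigma$, so the proposition follows.

\medskip\noindent
\textbf{Step 1:} \textit{Level sets.} The function $b|_{\partial N}$ is real-analytic, so it has finitely many critical values. We call a regular value $t$ \textit{good} if each component of $N\cap b^{-1}(t)$ meets $\partial N$ in at most two points. We claim that all but finitely many regular values are good.

Apart from finitely many values, the range of $b|_{\partial N}$ is a finite union of intervals $J$ such that $\partial N\cap b^{-1}(J)$ consists of finitely many disjoint arcs, each mapped homeomorphically onto $J$. Suppose that the claim fails. Then there are an interval $J$, three of these arcs, and three levels in $J$, each of which has a component meeting all three arcs.

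On each arc, join the three points so obtained by a tripod that otherwise lies outside $N$. The tripods can be chosen disjoint. The three components are disjoint continua, so they have disjoint connected neighborhoods in $N$. In each neighborhood, join the three points of the component by a tree. We obtain a graph in the sphere $S$ with a $K_{3,3}$ minor, which is impossible.

\medskip\noindent
\textbf{Step 2:} \textit{Matching the endpoints.} Let $t_0$ be good. The compact set $N\cap b^{-1}(t_0)$ has finitely many components that meet $\partial N$. Hence it is covered by disjoint, relatively open sets $V_1,\dots,V_m\subset N$, each containing at most one such component. Let $J$ be a sufficiently small open interval around $t_0$. Then $N\cap b^{-1}(J)\subset\bigcup_iV_i$, and each set $V_i\cap\partial N\cap b^{-1}(J)$ consists of at most two arcs, which are mapped diffeomorphically onto $J$.

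For $\phi\in C_c^\infty(J)$, the form $\theta_i=1_{V_i}\phi(b)\,db$ is a $\cB$-form on $N$. By \eqref{eq:period} and \eqref{eq:collar}, we have $\int_{\partial N}\theta_i=0$. Therefore, either $V_i$ contains none of these arcs, or it contains two, with $b$ increasing along one and decreasing along the other. In the second case, denote their points at level $t$ by $z_i^+(t)$ and $z_i^-(t)$, respectively.

Since $\omega(\theta_i,y_k)=0$, formula \eqref{eq:collar} gives
$$\int_J\phi(t)\bigl(y_k(z_i^+(t))-y_k(z_i^-(t))\bigr)\,dt=-\int_{V_i\cap G}\phi(b)\,db\wedge dy_k.$$
Let $J'\subset J$ be an open interval. Taking the supremum over $\phi\in C_c^\infty(J')$ with $|\phi|\leq1$, we obtain
$$\int_{J'}\bigl|y_k(z_i^+(t))-y_k(z_i^-(t))\bigr|\,dt\leq\int_{V_i\cap G\cap b^{-1}(J')}|\nabla b||\nabla y_k|.$$
It follows that
\begin{align*}
\left|\int_{\partial N\cap b^{-1}(J')}y\,db\right|&\leq\sum_i\int_{J'}\bigl|y(z_i^+(t))-y(z_i^-(t))\bigr|\,dt\\
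&\leq L\sum_{k=1}^n\int_{N\cap G\cap b^{-1}(J')}|\nabla b||\nabla y_k|.
\end{align*}
Almost all levels are covered by countably many disjoint intervals $J'$ of this type. Summing over them proves \eqref{eq:chain_claim}.
\end{proof}

\begin{corollary}\label{corollary:matching}
Let $\cB$ be admissible.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item\label{matching:1} If $y\in\cB^\circ$ extends continuously to each of $\overline\D$ and $\overline{\D^*}$, then $y\in\cA$.
\item\label{matching:2} If $y\in\cA$ and $\omega(b,y)=0$ for all $b\in\cB$, then $y\in\cB^\circ$.
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose that the two boundary values in \ref{matching:1} differ at $p\in\Sigma$. Then $\chi(y)=1_\D$ near $p$ for a suitable $\chi$. Let $\theta$ be a $\cB$-form of period $1$ supported near a sufficiently short arc around $p$. Proposition \ref{prop:chain} gives $0=\omega(\theta,\chi(y))=\omega(\theta,1_\D)=-1$, a contradiction. Part \ref{matching:2} follows from \eqref{eq:normalize} and part \ref{matching:1}.
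\end{proof}

\subsection{Isotropic algebras}
We define the \textit{center} of $\cA$ to be
$$\cC=\{c\in\cA:\omega(f,c)=0\text{ for all }f\in\cA\}.$$
Let $a,b\in\cA$, with $b$ nowhere constant. We denote by $\cB(a,b)$ the set of functions in $\cA$ that agree on $\Sigma$ with a smooth function of finitely many \textit{generators}. The generators are $a$, the elements of $\cC$, and the local functions of $b$. This is an admissible algebra containing $\cC$.

\begin{lemma}\label{lemma:isotropic}
If $\omega(f,a)=0$ for all $f\in\cB(a,b)$, then $\cB(a,b)$ is isotropic. In particular, $\cB(0,b)$ is isotropic.
\end{lemma}
\begin{proof}
Write $\cB=\cB(a,b)$ and $\cL=\cL(b)$. Let $\ell,\ell'$ be local functions of $b$. Near $\Sigma$ we have $d\ell\wedge d\ell'=0$, and $\ell'\,d\ell$ is an $\cA$-form. Hence
$$\omega(\ell,\ell')=\int_G\ell'\,d\ell\wedge d\zeta=\omega(\ell'\,d\ell,1)=0.$$
By Corollary \ref{corollary:matching} \ref{matching:2}, all generators lie in $\cL^\circ$. The chain rule now gives $\cB\subset\cL^\circ$, so $\omega(f,\ell)=0$ for all $f\in\cB$ and $\ell\in\cL$. Thus every generator is annihilated by all of $\cB$. By the same corollary the generators lie in $\cB^\circ$, and the chain rule gives $\cB\subset\cB^\circ$.
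\end{proof}

\section{Slit maps}\label{section:slit}

\subsection{Construction}
Let $\cB$ be admissible. Fix a smooth function $x_0$ on $G\setminus\{\infty\}$ that vanishes on $\D$ and near $\Sigma$, and equals $\Re z$ near $\infty$. The function $\Delta x_0$ has compact support in $\D^*\setminus\{\infty\}$ and integral zero. By the Poincar\'e inequality and the Riesz representation theorem, there exists $b_0\in\overline\cB$ with
\begin{equation}\label{eq:dirichlet}
\int_G\nabla b_0\cdot\nabla b=\int_G b\,\Delta x_0\quad\text{for all }b\in\overline\cB.
\end{equation}
The function $u=x_0+b_0$ is harmonic on $G\setminus\{\infty\}$, and $u-\Re z$ is harmonic at $\infty$. Let $v$ be a harmonic conjugate of $u$ on each component. For $b\in\cB$ and a cutoff $\zeta$ whose support misses that of $x_0$, we have
$$\omega(b,v)=\int_G\nabla(\zeta b)\cdot\nabla b_0=0.$$
By \eqref{eq:normalize}, after adding a constant to $v$ on $\D$, we have $v\in\cB^\circ$. Adding a global constant, we obtain a meromorphic function $F=u+iv$ on $G$ whose only pole is at $\infty$, with
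$$u\in\overline\cB,\qquad v\in\cB^\circ,\qquad F(z)=z+O(1/z).$$
We call $F$ a \textit{slit map} of $\cB$. Let $G'$ be the union of the components of $G$ on which $F$ is non-constant.

\begin{lemma}\label{lemma:slit}
The map $F$ is injective on $G'$, and $\widehat\C\setminus F(G')$ has area zero. For $b\in\cB$, the function $\widehat b=b\circ(F|_{G'})^{-1}$, which is defined a.e., has a distributional derivative in the horizontal direction equal to its derivative $\partial_1\widehat b$ on $F(G')$.
\end{lemma}
\begin{proof}
Let $\phi,\chi\in C_c^\infty(\R)$ have primitives $P,Q$. Then $P(u)\in\overline\cB$, and $Q(v)\in\cB^\circ$ by the chain rule. Let $n(w)$ be the number of preimages of $w=w_1+iw_2$ in $G'$. For large $\rho$, formula \eqref{eq:stokes} gives
$$\int_\C\phi(w_1)\chi(w_2)\,n(w)=\int_{G_\rho}dP(u)\wedge dQ(v)=\int_{|z|=\rho}P(u)\,dQ(v)=\int_\C\phi(w_1)\chi(w_2).$$
The last equality is Green's formula for the Jordan curve $F(\{|z|=\rho\})$. Thus $n=1$ a.e. Since $F$ is open on $G'$, it is injective there.

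Similarly, $b\,\phi(u)\in\overline\cB$, so $\int_{G_\rho}d(b\,\phi(u))\wedge dQ(v)=0$ for large $\rho$. Changing variables, we get
$$\int_\C\partial_1\widehat b\,\phi(w_1)\chi(w_2)=-\int_\C\widehat b\,\phi'(w_1)\chi(w_2).$$
Linear combinations of such products are dense among test functions.
\end{proof}

\subsection{Slit maps of isotropic algebras}

\begin{proposition}\label{prop:isotropic_slit}
Let $\cB$ be an isotropic admissible algebra with slit map $F=u+iv$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item\label{slit:1} The map $F$ is injective on $G$, and $\Gamma=\widehat\C\setminus F(G)$ has area zero.
\item\label{slit:2} For each $b\in\cB$ we have $b\circ F^{-1}\in W^{1,2}_{\loc}(\C)$.
\item\label{slit:3} The inverse $F^{-1}$ extends to a continuous surjection $\pi\colon\widehat\C\to S$ with $\pi(\Gamma)=\Sigma$, under which preimages of continua are continua.
\item\label{slit:4} For each $p\in\Sigma$, the set $K_p=\pi^{-1}(p)$ is a point or a vertical segment.
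\end{enumerate}
\end{proposition}

Note that $K_p$ is the cluster set of $F$ at $p$, and $K_p\subset\overline B(0,2)$ by \eqref{eq:normalized}. By \ref{slit:4}, the function $u$ extends continuously across $\Sigma$, and the oscillation of $v$ at $p$ equals $\diam K_p$. We set
$$s(F)=\sup_{p\in\Sigma}\diam K_p.$$

\begin{proof}
Since $\overline\cB\subset\cB^\circ$, both $u$ and $v$ lie in $\cB^\circ$. Suppose that $F\equiv w_0$ on $\D$. Choose $\psi_j\in C_c^\infty(\C)$ with $0\leq\psi_j\leq1$, $\psi_j(w_0)=1$, supports shrinking to $w_0$, and $\int|\nabla\psi_j|^2\to0$. Then $\psi_j\circ F\in\cB^\circ$ by the chain rule. Since $F$ is injective on $\D^*$, these functions converge to $1_\D$ in $W$. This contradicts $1_\D\notin\cB^\circ$. Hence $G'=G$, and \ref{slit:1} follows from Lemma \ref{lemma:slit}.

For \ref{slit:2}, we use the notation of the proof of that lemma. The chain rule gives $b\,\chi(v)\in\cB^\circ$, and $P(u)\in\overline\cB$. Therefore $\int_{G_\rho}d(b\,\chi(v))\wedge dP(u)=0$ for large $\rho$. As before, this identifies the vertical distributional derivative of $\widehat b$ with $\partial_2\widehat b$. Both derivatives lie in $L^2$, by the conformal invariance of energy.

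For \ref{slit:3}, suppose that $z_n\to p$ and $z_n'\to p'\neq p$ in $S$, where $z_n,z_n'\in G$, while $F(z_n)$ and $F(z_n')$ have the same limit $w$. Since $F$ is injective and open, we have $p,p'\in\Sigma$, so $w\neq\infty$. Choose $b\in\cB$ equal to $0$ near $p$ and to $1$ near $p'$. Using halves of standard neighborhoods, we find two connected open subsets of $F(G)$ that have $w$ in their closures and on which $\widehat b$ equals $0$ and $1$, respectively. Every small circle around $w$ meets both sets. Integrating in polar coordinates gives $\int|\nabla\widehat b|^2=\infty$, a contradiction. Since $F(G)$ is dense, $F^{-1}$ extends to a continuous surjection $\pi$, and $\pi(\Gamma)=\Sigma$.

Let $V$ be a standard neighborhood of $p\in\Sigma$, and let $U$ be the component of $\pi^{-1}(V)$ that contains $F(V\cap\D)$. The map $\pi\colon U\to V$ is proper and is a homeomorphism over $V\cap\D$. Thus it has degree $\pm1$ and is surjective. Hence $U$ also contains $F(V\cap\D^*)$, and by density $U=\pi^{-1}(V)$. Shrinking $V$ to $p$, we see that $K_p$ is connected. So all fibers of $\pi$ are connected, which completes the proof of \ref{slit:3}.

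Finally, write $u=x_0+b_0$ with $b_0\in\overline\cB$, absorbing the constant, and let $b_j\in\cB$ converge to $b_0$. The functions $g_j=(b_j+x_0)\circ\pi-\Re$ are continuous and lie in $W^{1,2}_{\loc}(\C)$. We have $\int|\nabla g_j|^2=\cE(b_j-b_0)\to0$, and $g_j+\Re$ is constant on $K_p$. By Lemma \ref{lemma:constant}, $\Re$ is constant on $K_p$. This proves \ref{slit:4}.
\end{proof}

\section{Points of zero capacity}\label{section:capacity}

In this section we assume \eqref{condition:W}. Take harmonic extensions of the test functions, compose them with a smooth function that vanishes at $0$ and equals $1$ near $1$, and multiply by a fixed cutoff. We obtain for each $p\in\Sigma$ functions $w\in\cA$ of arbitrarily small norm in $W$ that equal $1$ near $p$ and are supported in $N_{1/2}$. We call them \textit{barriers} at $p$.

A test function of small norm at $p$ cannot be constant on a fixed arc containing $p$. Hence, for each arc, the functions that are constant on it form a proper closed subspace of the Banach space $\cA$, normed by $\sup|\cdot|+\|\cdot\|_W$. By Baire's theorem, there exists a nowhere constant $b\in\cA$. Since $\cL(b)\subset\cA$, the algebra $\cA$ is admissible.

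\begin{lemma}\label{lemma:central}
If $F=u+iv$ is a slit map of $\cA$, then $v\in\cC$.
\end{lemma}
\begin{proof}
Let $w$ be a barrier at $p$, equal to $1$ on a standard neighborhood $V$ of $p$. By \eqref{eq:normalized}, the function $\widehat w$ of Lemma \ref{lemma:slit} vanishes outside $\overline B(0,4)$. It is absolutely continuous on almost every horizontal line, and it equals $1$ on the open set $F(V\cap G')$. Hence $\int|\partial_1\widehat w|\geq1$ on almost every horizontal line that meets this set. It follows that the length of $v(V\cap G')$ is at most
$$\int_{B(0,4)}|\partial_1\widehat w|\leq4\sqrt\pi\,\cE(w)^{1/2}.$$
The sets $V\cap\D$ and $V\cap\D^*$ are connected, so the oscillation of $v$ on each of them satisfies the same bound. Therefore $v$ extends continuously to $\Sigma$ from each side. Since $v\in\cA^\circ$, Corollary \ref{corollary:matching} gives $v\in\cA$, and thus $v\in\cC$.
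\end{proof}

\begin{lemma}\label{lemma:annihilator}
If $y\in W$ and $\omega(y,c)=0$ for all $c\in\cC$, then $y\in\overline\cA+\R1_\D$.
\end{lemma}
\begin{proof}
After subtracting an element of $\overline\cA$, we may assume that $\int\nabla y\cdot\nabla b=0$ for all $b\in\overline\cA$. In particular, $y$ is harmonic on $G$. Let $F=u+iv$ be a slit map of $\cA$, and let $\zeta$ be a cutoff whose support misses that of $x_0$. By Lemma \ref{lemma:central} and \eqref{eq:dirichlet},
$$0=\omega(y,v)=\int\nabla(\zeta y)\cdot\nabla b_0=-\int\nabla((1-\zeta)y)\cdot\nabla b_0=-\int y\,\Delta x_0.$$
If $y=y(\infty)+\Re(\alpha/z)+O(|z|^{-2})$ near $\infty$, then the last integral equals $2\pi\Re\alpha$, by Green's formula. Thus one directional derivative of $y$ vanishes at $\infty$.

The definitions of $\cA$, $\omega$, and $\cC$ are symmetric in the two disks and are invariant under conformal changes of coordinate in each disk. Hence the pole can be placed at any point of $G$ and in any direction. We conclude that $dy=0$.
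\end{proof}

\begin{proposition}\label{prop:approximable}
Let $\cB$ be an isotropic admissible algebra with $\cC\subset\cB$. Then every bounded $y\in\cB^\circ$ lies in $\overline\cA$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemma:annihilator}, we have $\cB^\circ\subset\overline\cA+\R1_\D$. Write $y=y_1+t1_\D$ with $y_1\in\overline\cA$. It suffices to show that $1_\D\in\overline\cA$ if $t\neq0$.

For $b\in\cB$ we have $by\in\cB^\circ$, by the chain rule, and $by_1\in\overline\cA$. Hence there exists $t_b\in\R$ such that $b-t_b$ lies in
$$\mathcal I=\{f\in\cA: f1_\D\in\overline\cA\}.$$
The set $\mathcal I$ is an ideal of $\cA$ that contains all functions of $\cA$ vanishing near $\Sigma$. Since $\cB$ separates points, there exists $p\in\Sigma$ such that the elements of $\mathcal I$ have no common zero in $\Sigma\setminus\{p\}$.

Let $w$ be a barrier at $p$. Some finite sum of squares of elements of $\mathcal I$ is positive on the intersection of $\Sigma$ with the support of $1-w$. Dividing by this sum near $\Sigma$, we see that $1-w\in\mathcal I$. Thus $(1-w)1_\D\in\overline\cA$. Letting $\|w\|_W\to0$, we obtain $1_\D\in\overline\cA$.
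\end{proof}

\section{Shrinking the slits}\label{section:shrinking}

We continue to assume \eqref{condition:W} until the proof of Theorem \ref{theorem:main}. We call $F$ a \textit{regular slit map} if it is a slit map of an isotropic admissible algebra that contains $\cC$. Such maps exist, by Lemma \ref{lemma:isotropic}. If $F=u+iv$ is regular, then $v$ is bounded near $\Sigma$, so $v\in\overline\cA$ by Proposition \ref{prop:approximable}.

\subsection{Continuous approximation}
We denote by $\osc(y,p)$ the oscillation of $y|_G$ at $p\in\Sigma$.

\begin{lemma}\label{lemma:selection}
Let $y\in\overline\cA$ be bounded and continuous on $G$, with $\osc(y,p)<\sigma$ for all $p\in\Sigma$. Then there exist $y_n\in\cA$ with $y_n\to y$ in $W$ and $|y_n-y|\leq2\sigma$.
\end{lemma}
\begin{proof}
Using a partition of unity in $\cA$, we patch together $y$ on $G$ and suitable constants near the points of $\Sigma$. We obtain $m\in\cA$ with $|m-y|\leq\sigma$. Let $y_n'\in\cA$ converge to $y$ and let $T$ be the truncation to $[-\sigma,\sigma]$. The functions $y_n=m+T(y_n'-m)$ have the required properties.
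\end{proof}

The next lemma replaces a regular slit map by a continuous map. The imaginary part is changed only where the real part has been made locally constant.

\begin{lemma}\label{lemma:commuting}
Let $F=u+iv$ be a regular slit map and $0<\delta<1$. There exist an open set $O\subset\R$ and a continuous map $\Phi=a+ib\colon S\setminus\{\infty\}\to\C$, with $a,b\in\cA$, such that the following statements hold.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item\label{comm:1} $\Phi=F$ outside $N_{1/2}$, $|\Phi-F|\leq4s(F)+6\delta$, and $\cE(\Phi-F)\leq C\delta$ for a universal constant $C$.
\item\label{comm:2} Near $\Sigma$ we have $a=\lambda\circ u$, where $\lambda$ is Lipschitz and locally constant on $O$.
\item\label{comm:3} $b=v$ on the set $\{z\in G\setminus\{\infty\}:u(z)\notin O\}$, and $b$ is nowhere constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a cutoff $\zeta$ supported in $N_{1/2}$. For $j\geq0$ we set
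$$\sigma_j=2^{-j}(s(F)+\delta)\quad\text{and}\quad C_j=\{u(p):p\in\Sigma,\ \diam K_p\geq\sigma_j\}.$$
The set $C_j$ is compact, because $p\mapsto\diam K_p$ is upper semicontinuous. Each vertical line over $C_j$ contains a segment of $\Gamma$ of length $\sigma_j$. Since $\Gamma$ has area zero, $C_j$ has measure zero.

Choose an open set $O\subset\R$ of measure less than $\delta$ that contains all sets $C_j$, as well as the values of $u$ on a countable dense subset of $\Sigma$. Choose $\chi_j\in C_c^\infty(O)$ with $0\leq\chi_j\leq1$ and $\chi_j=1$ on $C_{j+1}$.

We construct bounded functions $y_j\in\overline\cA$, continuous on $G$, such that
\begin{equation}\label{eq:osc}
\osc(y_j,p)\leq\diam K_p\quad\text{and}\quad\osc(y_j,p)<\sigma_j\quad\text{for all }p\in\Sigma.
\end{equation}
We start with $y_0=\zeta v$. Given $y_j$, take $y_j'\in\cA$ from Lemma \ref{lemma:selection} with $|y_j'-y_j|\leq2\sigma_j$, and set
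$$y_{j+1}=y_j+\zeta\,\chi_j(u)(y_j'-y_j).$$
The factor $\zeta\chi_j(u)$ lies in $\cA$. By dominated convergence, we may therefore choose $y_j'$ so close to $y_j$ that $\|y_{j+1}-y_j\|_W\leq2^{-j}\delta$. Moreover,
$$\osc(y_{j+1},p)=(1-\chi_j(u(p)))\osc(y_j,p),$$
and this vanishes if $\diam K_p\geq\sigma_{j+1}$. Thus \eqref{eq:osc} holds for $j+1$.

The series $\sum_j(y_{j+1}-y_j)$ converges in $W$ and uniformly, and its sum is bounded by $4\sigma_0$. By \eqref{eq:osc}, the function $b'=v+\sum_j(y_{j+1}-y_j)$ is continuous across $\Sigma$. It equals $v$ outside the open set
$$U=\{u\in O\}\cap\operatorname{int}N_{1/2}\subset S.$$

The set $U$ meets every arc of $\Sigma$. Hence the Banach space of functions in $\cA$ that vanish outside $U$ contains, for each arc, a function that is non-constant on that arc. By Baire's theorem, it contains a function $f$ with $\sup|f|+\|f\|_W<\delta$ such that $b=b'+f$ is nowhere constant. This gives \ref{comm:3}.

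Finally, let $\lambda(t)=t-|O\cap(-\infty,t)|$ and $a=u+\zeta(\lambda(u)-u)$. Then \ref{comm:2} holds and $|a-u|\leq\delta$. By \eqref{eq:normalized},
$$\cE(a-u)\leq2\delta^2\cE(\zeta)+2\operatorname{Area}\{w\in\overline B(0,4):\Re w\in O\}\leq C\delta.$$
Together with the estimates for $b$, this proves \ref{comm:1}.
\end{proof}

\begin{lemma}\label{lemma:new_algebra}
For $a,b$ as in Lemma \ref{lemma:commuting}, the algebra $\cB(a,b)$ is isotropic.
\end{lemma}
\begin{proof}
Let $\cB\supset\cC$ be the isotropic algebra that gives $F$. Let $\mathcal W$ be the set of functions that near $\Sigma$ have the form $g\circ F$, where $g\in W^{1,2}_{\loc}(\C)$ is locally bounded. This set is stable under smooth compositions. It contains $u$, $v$, $a$, and, by Proposition \ref{prop:isotropic_slit} \ref{slit:2}, all of $\cB$.

The pairing $\omega$ vanishes on $\mathcal W$. Indeed, we may take $g_1,g_2$ with compact support, and since $\Gamma$ has area zero,
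$$\omega(g_1\circ F,g_2\circ F)=\int_\C dg_1\wedge dg_2=0.$$

By Lemma \ref{lemma:isotropic}, it suffices to show that $\omega(f,a)=0$ whenever $f$ is a smooth function of $a$, of finitely many elements of $\cC$, and of local functions $\ell_1,\dots,\ell_n$ of $b$. Using a partition of unity $\{f_k\}$ in $\cB$, we write
$$\ell_i=\sum_kf_k\,\phi_{ik}(b)\quad\text{near }\Sigma,$$
with smooth functions $\phi_{ik}$. Let $f^*$ be obtained from $f$ by replacing $b$ with $v$ in these formulas. Then $f^*\in\mathcal W$, and near $\Sigma$ we have $f^*=f$ on $\{u\notin O\}$. On the other hand, near $\Sigma$ we have $da=0$ on $\{u\in O\}$. Hence, for a cutoff $\zeta$ with small support,
$$\omega(f,a)=\int_Gd(\zeta f)\wedge da=\int_Gd(\zeta f^*)\wedge da=\omega(f^*,a)=0.\qedhere$$
\end{proof}

\subsection{The shrinking step}

\begin{proposition}[Shrinking]\label{prop:shrinking}
Let $F$ be a regular slit map and $\varepsilon>0$. There exists a regular slit map $\widetilde F$ with
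$$s(\widetilde F)\leq\varepsilon,\qquad\sup_G|\widetilde F-F|\leq4s(F)+\varepsilon,\qquad\cE(\widetilde F-F)\leq\varepsilon.$$
\end{proposition}

\begin{proof}
Let $\eta=\min\{\varepsilon/4,1\}$, and let $\delta>0$ be small, depending only on $\varepsilon$. Take $\Phi=a+ib$ from Lemma \ref{lemma:commuting}, and let $\widetilde F$ be a slit map of $\cB(a,b)$. It is regular by Lemma \ref{lemma:new_algebra}. Denote by $\pi,\widetilde\pi$ the extensions of $F^{-1},\widetilde F^{-1}$, and define
$$g(w)=\Phi(\widetilde\pi(w))-w,\quad w\in\C.$$

Since $a,b\in\cB(a,b)$, the map $g$ is continuous and lies in $W^{1,2}_{\loc}(\C)$. It is holomorphic and $O(1/w)$ near $\infty$, so $\int|\partial g|^2=\int|\bar\partial g|^2$. The set $\widetilde F(G)$ has full measure and $F$ is holomorphic, so conformal invariance gives
\begin{equation}\label{eq:energy}
\cE(\Phi-\widetilde F)=\int_\C|\nabla g|^2=4\int_\C|\bar\partial g|^2=4\int_G|\bar\partial(\Phi-F)|^2\leq C\delta.
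\end{equation}
Thus $\cE(\widetilde F-F)\leq\varepsilon$ if $\delta$ is small.

For $p\in\Sigma$, the function $\Im g+\Im$ is constant on the vertical segment $\widetilde\pi^{-1}(p)$. By \eqref{eq:energy} and Lemma \ref{lemma:constant}, we have $s(\widetilde F)\leq3\eta$ if $\delta$ is small.

It remains to prove the uniform estimate. By \eqref{eq:normalized}, there exists $\rho\geq2$, depending only on $\eta$, such that $|\widetilde F-F|\leq\eta$ on $\{|z|\geq\rho\}$. Since $\Phi=F$ there, we have $|g|\leq\eta$ on the continuum $E_2=\widetilde F(\{|z|=\rho\})$. This continuum lies in $\overline B(0,2\rho)$ and has diameter at least $1$.

Let $\kappa=4s(F)+6\delta$. By continuity, $|\Phi(\pi(w))-w|\leq\kappa$ for all $w\in\C$. Suppose that $z_0\in G_\rho$ satisfies
$$F(z_0)-\widetilde F(z_0)=te,\quad\text{where }|e|=1\text{ and }t>\kappa+3\eta.$$
Let $\Lambda$ be the ray from $F(z_0)$ in the direction $e$, together with $\infty$. By Proposition \ref{prop:isotropic_slit} \ref{slit:3}, the set $E=\widetilde\pi^{-1}(\pi(\Lambda))$ is a continuum that contains $\widetilde F(z_0)$ and $\infty$. For $w\in E\cap\C$ we have
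$$\Re\bigl(\bar e\,\Phi(\widetilde\pi(w))\bigr)\geq\Re\bigl(\bar e\,F(z_0)\bigr)-\kappa.$$
Choose a continuum $E_1\subset E\cap\overline B(\widetilde F(z_0),\eta)$ of diameter at least $\eta$. Then $E_1\subset\overline B(0,2\rho+1)$, and on $E_1$ we have
$$\Re(\bar e g)\geq t-\kappa-\eta>2\eta.$$
Lemma \ref{lemma:loewner} gives $\int|\nabla g|^2\geq c(\eta,2\rho+1)$, which contradicts \eqref{eq:energy} if $\delta$ is small. Hence $|\widetilde F-F|\leq4s(F)+6\delta+3\eta$ on $G$, and this is at most $4s(F)+\varepsilon$ for small $\delta$.
\end{proof}

\subsection{Proof of Theorems \ref{theorem:main} and \ref{theorem:area}}

Suppose first that $h$ is a welding. Let $F\colon S\to\widehat\C$ be a homeomorphism that is conformal on $G$, and let $p\in\Sigma$. Choose smooth functions $\psi_j\colon\widehat\C\to[0,1]$ with $\psi_j(F(p))=1$, supports shrinking to $F(p)$, and $\int|\nabla\psi_j|^2\to0$. Then $\psi_j\circ F\in\cA$, and $\psi_j\circ F\to0$ in $W$. Taking traces, we see that $\capa_h(p)=0$. Note that the supports of these test functions shrink to $p$.

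Conversely, suppose that \eqref{condition:W} holds. Starting from any regular slit map $F_0$ and applying Proposition \ref{prop:shrinking} repeatedly, we obtain regular slit maps $F_k$, $k\geq1$, with
$$s(F_k)\leq4^{-k},\qquad\sup_G|F_{k+1}-F_k|\leq5\cdot4^{-k},\qquad\cE(F_{k+1}-F_k)\leq4^{-k}.$$
Thus there is a meromorphic function $F$ on $G$ such that $F_k-F\to0$ uniformly and in energy. The oscillation of $F_k$ at each point of $\Sigma$ is at most $2\cdot4^{-k}$, so $F$ extends to a continuous map $S\to\widehat\C$.

The map $F$ is non-constant on $\D^*$. By the reflection principle, it is non-constant on every arc of $\Sigma$, and hence also on $\D$. By Hurwitz's theorem, $F$ is injective on $G$. Since $F$ is open on $G$ and $G$ is dense in $S$, it follows that $F(\Sigma)\cap F(G)=\emptyset$.

Suppose that $F(p)=F(q)$ for distinct points $p,q\in\Sigma$. The chord of $\D$ from $p$ to $q$ is mapped onto a Jordan curve $\gamma\subset F(\D)\cup\{F(p)\}$. The two parts into which the chord divides $\D$ are mapped to different sides of $\gamma$. The connected set $F(\D^*)$ lies on one side. Let $I\subset\Sigma$ be the arc that bounds the part mapped to the other side. Then $F(I)$ lies in the closures of both sides, so
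$$F(I)\subset\gamma\setminus F(\D)=\{F(p)\}.$$
This contradicts the fact that $F$ is non-constant on $I$.

Therefore $F$ is a continuous injection between spheres, and hence a homeomorphism. The maps $\phi=F|_{\overline\D}$ and $\psi=F|_{\overline{\D^*}}$ satisfy $\phi=\psi\circ h$ on $\mathbb S^1$. This proves Theorem \ref{theorem:main}.

Finally, since $F_k(G)$ has full measure, $\int_{G_2}|F_k'|^2$ equals the area enclosed by the curve $F_k(\{|z|=2\})$. By the convergence in energy, the same identity holds for $F$. Hence $F(\Sigma)$ has area zero. Since every welding satisfies \eqref{condition:W}, this proves Theorem \ref{theorem:area}.\qed

\section{Local weldings and conjugacies}

\begin{proof}[Proof of Corollary \ref{corollary:local}]
Let $p\in\mathbb S^1$, and suppose that $h$ agrees with a welding $h_p$ on an open arc $I\ni p$. In particular, $h$ is orientation-preserving. By the first part of the proof of Theorem \ref{theorem:main}, there exist continuous functions $u_j$ supported in $I$ with $u_j(p)=1$ and
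$$\|u_j\|_{1/2}+\|u_j\circ h_p^{-1}\|_{1/2}\to0.$$
Since $u_j\circ h^{-1}=u_j\circ h_p^{-1}$, we have $\capa_h(p)=0$. The conclusion follows from Theorem \ref{theorem:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:conjugacy}]
Suppose that $h$ agrees with a welding $h_0$ on an open arc $I$, and let $p\in\mathbb S^1$. An expansive covering map of the circle is topologically conjugate to $z^d$ or $\bar z^d$ for some $d\geq2$; see \cite{LN24}*{Section 3}. Hence there exist an even integer $n$ and a point $q\in I$ with $f^{\circ n}(q)=p$.

A quasisymmetric embedding of a short closed arc extends to a quasisymmetric homeomorphism of the circle. Thus there exist orientation-preserving quasisymmetric homeomorphisms $\alpha,\beta$ of $\mathbb S^1$ such that $\alpha=f^{\circ n}$ near $q$ and $\beta=g^{\circ n}$ near $h(q)$. Near $p$ we have
$$h=\beta\circ h\circ\alpha^{-1}=\beta\circ h_0\circ\alpha^{-1}.$$
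Composition with a quasisymmetric homeomorphism is a bounded operator on $H^{1/2}$ modulo constants \cite{NS95}. Moreover, we may use bounded test functions for $h_0$ with shrinking supports, so their $L^2$ norms tend to zero after composition. Hence $\beta\circ h_0\circ\alpha^{-1}$ satisfies \eqref{condition:W} and is a welding. The conclusion follows from Corollary \ref{corollary:local}.
\end{proof}

\begin{bibdiv}
\begin{biblist}

\bib{AJKS11}{article}{
 author={Astala, Kari}, author={Jones, Peter}, author={Kupiainen, Antti}, author={Saksman, Eero},
 title={Random conformal weldings},
 journal={Acta Math.}, volume={207}, date={2011}, pages={203\ndash 254},
}

\bib{Bis07}{article}{
 author={Bishop, Christopher~J.},
 title={Conformal welding and Koebe's theorem},
 journal={Ann. of Math. (2)}, volume={166}, date={2007}, pages={613\ndash 656},
}

\bib{Cou50}{book}{
 author={Courant, Richard},
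 title={Dirichlet's principle, conformal mapping, and minimal surfaces},
 publisher={Interscience, New York}, date={1950},
}

\bib{Dav86}{book}{
 author={Daverman, Robert~J.},
 title={Decompositions of manifolds},
 publisher={Academic Press, Orlando, FL}, date={1986},
}

\bib{Dav88}{article}{
 author={David, Guy},
 title={Solutions de l'\'equation de Beltrami avec $\|\mu\|_\infty=1$},
 journal={Ann. Acad. Sci. Fenn. Ser. A I Math.}, volume={13}, date={1988}, pages={25\ndash 70},
}

\bib{Ham02}{incollection}{
 author={Hamilton, David~H.},
 title={Conformal welding},
 booktitle={Handbook of complex analysis: geometric function theory, Vol. 1},
 publisher={North-Holland, Amsterdam}, date={2002}, pages={137\ndash 146},
}

\bib{Hei01}{book}{
 author={Heinonen, Juha},
 title={Lectures on analysis on metric spaces},
 publisher={Springer-Verlag, New York}, date={2001},
}

\bib{JS00}{article}{
 author={Jones, Peter~W.}, author={Smirnov, Stanislav~K.},
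 title={Removability theorems for Sobolev functions and quasiconformal maps},
 journal={Ark. Mat.}, volume={38}, date={2000}, pages={263\ndash 279},
}

\bib{Leh70}{incollection}{
 author={Lehto, Olli},
 title={Homeomorphisms with a given dilatation},
 booktitle={Proceedings of the 15th Scandinavian Congress (Oslo, 1968)},
 publisher={Springer, Berlin}, date={1970}, pages={58\ndash 73},
}

\bib{LV73}{book}{
 author={Lehto, O.}, author={Virtanen, K.~I.},
 title={Quasiconformal mappings in the plane},
 publisher={Springer-Verlag, New York-Heidelberg}, date={1973},
}

\bib{LN24}{article}{
 author={Luo, Yusheng}, author={Ntalampekos, Dimitrios},
 title={Piecewise quasiconformal dynamical systems of the unit circle},
 date={2024}, note={arXiv:2411.14203},
}

\bib{LMMN25}{article}{
 author={Lyubich, Mikhail}, author={Merenkov, Sergei}, author={Mukherjee, Sabyasachi}, author={Ntalampekos, Dimitrios},
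 title={David extension of circle homeomorphisms, welding, mating, and removability},
 journal={Mem. Amer. Math. Soc.}, date={2025}, note={arXiv:2010.11256},
}

\bib{Moo29}{article}{
 author={Moore, R.~L.},
 title={Concerning triodic continua in the plane},
 journal={Fund. Math.}, volume={13}, date={1929}, pages={261\ndash 263},
}

\bib{NS95}{article}{
 author={Nag, Subhashis}, author={Sullivan, Dennis},
 title={Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle},
 journal={Osaka J. Math.}, volume={32}, date={1995}, pages={1\ndash 34},
}

\bib{Nta26}{article}{
 author={Ntalampekos, Dimitrios},
 title={CNED sets and Sobolev removability},
 date={2026}, note={arXiv:2612.05424},
}

\bib{Oik61}{article}{
 author={Oikawa, K\^otaro},
 title={Welding of polygons and the type of Riemann surfaces},
 journal={K\=odai Math. Sem. Rep.}, volume={13}, date={1961}, pages={37\ndash 52},
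}

\bib{OAI26}{article}{
 author={OpenAI},
 title={Removable boundaries and rigidity of circle domains},
 date={2026}, note={Preprint},
}

\bib{Pfl60}{article}{
 author={Pfluger, Albert},
 title={Ueber die Konstruktion Riemannscher Fl\"achen durch Verheftung},
 journal={J. Indian Math. Soc. (N.S.)}, volume={24}, date={1960}, pages={401\ndash 412},
}

\bib{Pom75}{book}{
 author={Pommerenke, Christian},
 title={Univalent functions},
 publisher={Vandenhoeck \& Ruprecht, G\"ottingen}, date={1975},
}

\bib{Raj17}{article}{
 author={Rajala, Kai},
 title={Uniformization of two-dimensional metric surfaces},
 journal={Invent. Math.}, volume={207}, date={2017}, pages={1301\ndash 1375},
}

\bib{Rod25}{article}{
 author={Rodriguez, Alex},
 title={Every circle homeomorphism is a composition of two conformal weldings},
 date={2025}, note={Preprint},
}

\bib{Vai85}{article}{
 author={Vainio, Juhani~V.},
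 title={Conditions for the possibility of conformal sewing},
 journal={Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes}, volume={53}, date={1985},
}

\bib{You18}{article}{
 author={Younsi, Malik},
 title={Removability and non-injectivity of conformal welding},
 journal={Ann. Acad. Sci. Fenn. Math.}, volume={43}, date={2018}, pages={463\ndash 473},
}

\end{biblist}
\end{bibdiv}
\end{document}
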